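\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.2cm]{geometry}

\title{Non-vanishing of quadratic twists of symmetric power $L$-functions\\ and determination of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
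\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ that is potentially ordinary or potentially multiplicative at $2$, and potentially multiplicative at some odd prime. For every odd $n$ we show that infinitely many quadratic twists of $L(\Sym^nE,s)$ are nonzero at the center. For these twists the $p$-adic $L$-functions at odd ordinary primes are nonzero, and we deduce that twisted central values determine $E$ up to isogeny and quadratic twist. The proof constructs twists whose $2$-adic Selmer group vanishes, and shows that a central zero would produce a Selmer class.
\end{abstract}

\section{Introduction}

Our main result is a central non-vanishing theorem for $L$-functions of arbitrarily large degree. Throughout, $E$ is an elliptic curve over $\Q$ without complex multiplication and $n=2m-1$ is a positive odd integer. By Newton and Thorne \cite{NT}, $L(\Sym^nE,s)$ is the $L$-function of a cusp form on $\GL(n+1)$. Its center is $s=m$, and we write $w_n(E)$ for its root number. Twisting it by the character $\chi_d$ of $\Q(\sqrt d)$ replaces $E$ by the quadratic twist $E_d$.

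\begin{thm}\label{main}
Suppose that $\mathrm{ord}_2\,j(E)\le 0$ and that $\mathrm{ord}_\ell\, j(E)<0$ for some odd prime $\ell$. Then for every odd $n=2m-1$ there are infinitely many square free $d$ of each sign such that
\[
L(\Sym^nE_d,m)\neq0 .
\]
Suppose further that $w_n(E)=+1$ and that
\begin{equation}\tag{$*$}
\text{$E$ is good ordinary or non-split multiplicative at $2$, and multiplicative at $\ell$.}
\end{equation}
Then infinitely many such $d$ are positive and are squares at any prescribed finite set of primes.
\end{thm}

For $n=1$ this goes back to Waldspurger \cite{Wa}; see also \cite{FH}. Analytic methods have reached quadratic twists in degree three \cite{BFH}. With Dirichlet characters of unrestricted order, the results of \cite{BR,Luo} reach the center in degree at most three, and Radziwi\l\l\ and Yang \cite{RY} reach it in degree four. Dimitrov, Januszewski and Raghuram \cite{DJR} treat $\GL(2m)$ by congruences with a non-central critical value, but $\Sym^nE$ has no such value. We know of no result in the literature that gives a non-vanishing quadratic twist for $n\ge3$, or a non-vanishing Dirichlet twist for $n\geq5$.

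Call a Dirichlet character \emph{wild at $p$} if its order and conductor are powers of $p$. Theorem \ref{main} gives an analogue of Rohrlich's theorem \cite{Ro}.

\begin{cor}\label{rohr}
Let $d$ be as in Theorem \ref{main} and let $p$ be an odd prime of good ordinary reduction for $E_d$. Then the $p$-adic $L$-function of $\Sym^nE_d$ is nonzero, and $L(\Sym^nE_d,\chi,m)\ne0$ for all but finitely many $\chi$ wild at $p$.
\end{cor}

Luo and Ramakrishnan \cite{LR} showed that a newform is determined by its twisted central values, and Chinta and Diaconu \cite{CD} proved a version for $\GL(3)$. Nastasescu \cite{Na}, whose paper is our starting point, recovered $E$ up to isogeny and quadratic twist from the $p$-adic $L$-function of $\Sym^2E$. Her method averages wild twists, and for tempered forms on $\GL(n+1)$ it works to the right of $n/(n+2)$ in the unitary normalization. For odd $n$ the only critical point is $1/2$. Allowing $p$ to vary, we obtain:

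\begin{thm}\label{det}
Let $E$ be as in the first sentence of Theorem \ref{main}, and let $E'/\Q$ be an elliptic curve without complex multiplication. Suppose that for some odd $n=2m-1$ and some constant $C$,
\[
L(\Sym^nE,\chi,m)=C\,L(\Sym^nE',\chi,m)
\]
for all but finitely many primitive Dirichlet characters $\chi$. Then $E'$ is isogenous to a quadratic twist of $E$.
\end{thm}

Theorem \ref{main} is deduced from two results on the Bloch--Kato Selmer group \cite{BK}. Let $T_2E$ be the $2$-adic Tate module, and put
\[
V_n(E)=\Sym^n(T_2E\otimes\Q_2)(1-m),\qquad h_n(E)=\dim H^1_f(\Q,V_n(E)).
\]
The first result is proved in Section 3.

\begin{thm}\label{sel}
For every finite set $S$ of places there are infinitely many square free $d$, squares at all places of $S$, with $h_n(E_d)\le1$.
\end{thm}

Lowering Selmer ranks by twisting is the method of Mazur and Rubin \cite{MR}. The use of grids of twists and of higher governing symbols is due to Smith \cite{Sm}. Our representation is highly reducible modulo $2$ when $n$ is large, so we work with the lattice generated by the Selmer classes themselves and prove a reciprocity law valid for any lattice. The second result is proved in Section 5.

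\begin{thm}\label{conv}
Suppose $E$ is good ordinary or non-split multiplicative at $2$. Let $D<0$ be square free with $D\equiv1\pmod 8$ and $w_n(E)=w_n(E_D)$. If $h_n(E)=h_n(E_D)=0$, then $L(\Sym^nE,m)\,L(\Sym^nE_D,m)\neq0$.
\end{thm}

The proof follows the strategy of Skinner and Urban \cite{SU} and of Bella\"iche and Chenevier \cite{BC}; see also Mundy's work on the symmetric cube and on monodromy in such arguments \cite{Mu}. The theorems of \cite{SU} and of Wan \cite{Wan} exclude the two central Hodge--Tate weights, which always occur in $V_n(E)$. We use instead a holomorphic cusp form of irregular weight, and move it to regular weight as in Taylor \cite{Ta}.

Section 4 contains the parity computation that joins Theorems \ref{sel} and \ref{conv}. For $n=1$, Smith's work has recently been combined with converse theorems at $2$ to give density statements \cite{BT,OA}; those results are not used here. Theorem \ref{conv} uses Mok's classification \cite{Mok} for quasi-split unitary groups, whose outstanding inputs are supplied in \cite{AGIKMS,HD}.

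\section{Preliminaries}

Let $G$ be the absolute Galois group of $\Q$, let $G_v$ be a decomposition group at $v$, and let $\eps$ be the $2$-adic cyclotomic character. A character is \emph{trivial at $v$} if it is trivial on $G_v$. Cochains are continuous.

The representation $V=V_n(E)$ has a perfect alternating pairing $\langle\ ,\ \rangle$ with values in $\Q_2(1)$. By Serre's open image theorem it is absolutely irreducible on every open subgroup of $G$. At odd primes it is \emph{pure} of weight $-1$: the $i$-th power of the monodromy operator maps the part of Frobenius weight $-1+i$ isomorphically onto the part of weight $-1-i$. Hence
\begin{equation}\label{acyclic}
H^i(k,V)=0\quad\text{for all $i$ and all finite extensions $k$ of $\Q_v$, $v$ an odd prime.}
\end{equation}
For every place $v$, the space $H^1_f(\Q_v,V)$ is its own orthogonal complement and $H^2(\Q_v,\Z_2(1))$ is torsion free.

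The unitary cuspidal representation $\pi$ of $\GL(2m,\mathbb A_\Q)$ attached to $V$ is tempered and of symplectic type, and stays cuspidal over every quadratic field. Suppose that $E$ is multiplicative at an odd prime $\ell$, and that
\begin{equation}\label{adm}
\chi_d\text{ is unramified at $\ell$, and trivial at $2$ and at the other bad primes of $E$.}
\end{equation}
The conductor of $\pi$ has odd exponent $n$ at $\ell$, and $\pi_\infty$ is unchanged by the sign character. The usual formula for twisted $\epsilon$-factors therefore gives
\begin{equation}\label{root}
w_n(E_d)=\chi_d(-1)^m\chi_d(\ell)\,w_n(E).
\end{equation}

We record two known lemmas. For the second, compare \cite{KMR}.

\begin{lem}\label{chev}
Let $f_1,\dots,f_a$ be integer polynomials in $b$ variables, of degree at most $D$ and without constant term. If $b>2^kDa$, they have a common nonzero root modulo $2^k$ in $\{0,1\}^b$.
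\end{lem}
\begin{proof}
We may take the coefficients nonnegative, so that $f_i$ is a sum of monomials. On $\{0,1\}^b$ the function $\binom{f_i}{2^j}$ is an elementary symmetric function of these monomials, of degree at most $2^jD$. It is even for all $j<k$ if and only if $2^k\mid f_i$. Apply the Chevalley--Warning theorem.
\end{proof}

\begin{lem}\label{triple}
Let a finite abelian group carry a quadratic form $Q$ with perfect polar form $b$. Let $X,Y,Z$ be Lagrangian subgroups, meaning that $Q$ vanishes on each and each is its own orthogonal complement. Then $|X\cap Y|\,|Y\cap Z|\,|Z\cap X|\equiv|X|$ modulo rational squares.
\end{lem}
\begin{proof}
On $Z'=Z\cap(X+Y)$ the pairing $(x+y,x'+y')\mapsto b(x,y')$ is well defined and alternating. Since $Z'^\perp=Z+(X\cap Y)$, its kernel is $(Z\cap X)+(Z\cap Y)$ and $|Z'|=|Z|\,|X\cap Y\cap Z|/|X\cap Y|$. The kernel has square index in $Z'$, which is the assertion.
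\end{proof}

\section{Selmer groups of quadratic twists}

In this section we prove Theorem \ref{sel}. If it failed, a pair of Selmer classes could be continued over a large grid of twists, with polynomial dependence on the twist. We will show that this contradicts Hilbert reciprocity.

Enlarge $S$ to contain $2$, $\infty$ and the bad primes. There are infinitely many primes $\ell_0\notin S$ such that $\chi_{\ell_0}$ is trivial at $S$ and, if $3$ divides $[\Q(E[2]):\Q]$, the Frobenius at $\ell_0$ has order $3$ on $E[2]$. It suffices to find a suitable $d$ divisible by a given $\ell_0$. Among the $d$ divisible by $\ell_0$ that are squares at $S$, choose one minimizing $h=h_n(E_d)$. Replace $E$ by $E_d$ and add the prime factors of $d$ to $S$. Now $\dim H^1_f(\Q,V)=h$, and
\begin{equation}\label{min}
\dim H^1_f(\Q,V\otimes\chi)\ge h\quad\text{for $\chi$ quadratic, trivial at $S\setminus\{\ell_0\}$, unramified at $\ell_0$.}
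\end{equation}
We assume $h\ge2$ for the rest of the section.

Let $\rho$ be the action on $V$, let $R$ be the $\Z_2$-span of $\rho(G)$, and let $\mathfrak r$ be its Jacobson radical. Let $g_*\in G_{\ell_0}$ be the product of an inertia element acting by $-1$ and the prime-to-$2$ part of a Frobenius element. Then $\rho(g_*)=-\zeta$ with $\zeta^3=1$. Both $\eps$ and all quadratic characters unramified at $\ell_0$ are trivial on $g_*$. Simple $R$-modules are representations of $\mathrm{Gal}(\Q(E[2])/\Q)$, so $\zeta$ fixes no nonzero vector in a nontrivial one.

For a finite set $x$ of primes outside $S$ put $\chi_x=\prod_{q\in x}\chi_q$. Let $Z_x$ be the space of cocycles $G\to V\otimes\chi_x$ that vanish on $G_{\ell_0}$ and have class in $H^1_f$. By \eqref{acyclic}, $Z_x\cong H^1_f(\Q,V\otimes\chi_x)$. Two independent elements of $Z_\emptyset$ give a cocycle $c_\emptyset:G\to V^2$. The $\Z_2$-span $M$ of its values is $G$-stable, and is a full lattice by absolute irreducibility. Let $B$ be the multiple of the symmetric form $\langle v_1,v_2'\rangle+\langle v_1',v_2\rangle$ on $V^2$ for which $B(M,M)=\Z_2$.

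\paragraph{Dependence on the twist.}
For $\Sigma\supset S$ let $\cG_\Sigma$ be the Galois group over $\Q$ of the maximal pro-$2$ extension of $\Q(E[2])$ unramified outside $\Sigma$. Elements of $Z_x$ factor through $\cG_{S\cup x}$. Choose $g_1,\dots,g_s\in G$ generating $\cG_S$, with $g_1=g_*$, and let $\mathfrak F_0$ be the free profinite group on these letters.

Let $N\geq3$ be an integer, fixed below. Choose an open normal subgroup $\Omega\subset\mathfrak F_0$ on which $\rho\equiv1\bmod 2^NR$ and $\eps\equiv1\bmod 2^N$, and on which all quadratic characters of $\mathfrak F_0$ and all cocycles $\mathfrak F_0\to R/2R$ are trivial. A \emph{pool} is a finite set $\cQ$ of primes outside $S$, each with a chosen generator $\sigma_q$ of tame inertia and Frobenius element $F_q$ in $G_q$, such that
\[
F_q\in g_*\Omega\ \text{ in }\cG_S,\qquad \chi_{q'}(F_q)=1\ \text{ for all }q,q'\in\cQ .
\]
For $q'=q$ the last condition only normalizes $F_q$. Chebotarev's theorem gives arbitrarily large pools. Each $q\in\cQ$ is $1$ modulo $2^N$. By quadratic reciprocity $\chi_q$ is trivial at $S\setminus\{\ell_0\}$ and at the other primes of $\cQ$, while $\chi_q(\ell_0)=-1$.

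For $x\subset\cQ$ let $e_q(x)$ be $1$ if $q\in x$ and $0$ otherwise. Let $\Lambda$ be the $\Z_2$-algebra of functions generated by the $2e_q$; it contains $x\mapsto\chi_x(g)$ for each $g$. The free profinite group $\mathfrak F$ on the letters $g_j,\sigma_q$ maps onto $\cG_{S\cup\cQ}$, as one checks modulo the Frattini subgroup of the pro-$2$ kernel of the action on $E[2]$. For a letter $a$, let $\partial_a:\mathfrak F\to R\otimes\Lambda$ be the cocycle equal to $1$ at $a$ and $0$ at the other letters. Every $c\in Z_x$ satisfies
\begin{equation}\label{fox}
c(f)=\sum_a\partial_af(x)\,c(a)\qquad(f\in\mathfrak F).
\end{equation}
We call a function of $x$ \emph{polynomial} if for each $k$ it is, modulo $2^k$, a polynomial in the $e_q$ of degree at most $D(k)$, where $D(k)$ does not depend on $N$ or on the pool.

\begin{lem}\label{poly}
There are polynomial functions $P_{qj}$ with values in $2R$ such that $c(\sigma_q)=\sum_jP_{qj}(x)c(g_j)$ for all $x\subset\cQ$ and $c\in Z_x$.
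\end{lem}
\begin{proof}
By \eqref{acyclic}, $c$ is a coboundary on $G_q$. Hence $c(\sigma_q)=e_q(x)A_qc(F_q)$, where
\[
A_q=2(1-\rho(F_q))^{-1}\equiv1-\zeta+\zeta^2\pmod{2^{N-1}R}.
\]
In particular $A_q$ kills all nontrivial simple modules. Write $F_q=g_*f_q$, where $f_q\in\mathfrak F$ is an element of $\Omega$ times an element of the normal closure of the $\sigma$'s. Since $c(g_*)=0$, we obtain
\begin{equation}\label{loc}
c(\sigma_q)=e_q\Big(\sum_ja_{qj}\,c(g_j)+\sum_{q'}b_{qq'}\,c(\sigma_{q'})\Big),
\end{equation}
with $a_{qj}=-A_q\zeta\,\partial_{g_j}f_q$ and $b_{qq'}=-A_q\zeta\,\partial_{\sigma_{q'}}f_q$ in $R\otimes\Lambda$.

Modulo $2R$, the cocycle $\partial_{g_j}(\cdot)(x)$ vanishes on $\Omega$ and on the normal closure of the $\sigma$'s. So $a_{qj}$ has values in $2R$. The exponent sum of $\sigma_{q'}$ in $f_q$ is even because $\chi_{q'}(F_q)=1$. So the values of $b_{qq'}$ also kill the trivial simple module, and lie in $\mathfrak r$. We may therefore solve \eqref{loc} by a geometric series. A fixed power of $\mathfrak r$ lies in $2R$, so modulo $2^k$ only $O(k)$ terms of the series survive. Elements of $\Lambda$ have degree less than $k$ modulo $2^k$, and the lemma follows.
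\end{proof}

The map $c\mapsto(c(g_j))_j$ embeds $Z_\emptyset$ in $V^s$. Its image is cut out by linear relations among the values of $c$ on words of $\mathfrak F_0$ that represent $1$, or elements of $G_{\ell_0}$ or $G_2$. Select $\dim V^s-h$ independent relations, and $h$ linear forms on $V^s$ that are independent on $Z_\emptyset$. Scale them to be integral on a stable lattice $T$ with $M\subset T^2$.

Multiply each word by an element of the normal closure of the $\sigma$'s, so that it represents the same element of $G$ in $\cG_{S\cup\cQ}$. As $\chi_x$ is trivial at $2$, the resulting relations hold on every $Z_x$. By \eqref{fox} and Lemma \ref{poly}, the relations and the $h$ forms make up a square matrix $\bA(x)$ on $V^s$ with polynomial entries. The matrix $\bA(\emptyset)$ is invertible and independent of the pool. When a pool is enlarged we modify words only by the normal closure of the new $\sigma$'s, so that $\bA$ and $P_{qj}$ keep their values on old subsets.

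If $\bA(x)$ is invertible, the relations have an $h$-dimensional solution space. This space contains $Z_x$, and so equals $Z_x$ by \eqref{min}. We can then define $c_x\in Z_x^2$ by
\[
\bA(x)(c_x(g_j))_j=\bA(\emptyset)(c_\emptyset(g_j))_j .
\]
Choose $\kappa\geq0$ with $2^\kappa\bA(\emptyset)^{-1}(T^2)^s\subset M^s$. If $\bA(x)\equiv\bA(\emptyset)\bmod2^{\kappa+k}$ with $k\ge1$, then $\bA(x)$ is invertible and satisfies the same inclusion, and $c_x(g_j)\equiv c_\emptyset(g_j)\bmod 2^kM$. In that case the values of $c_x$ span $M$, and $c_x(\sigma_q)\in2M$. We now fix
\[
r=\max(D(\kappa+1),\,2\kappa+8),\qquad N=3r .
\]

\paragraph{The grid.}
Given disjoint sets of primes $X_0,\dots,X_r$, a \emph{vertex} is the union of $X_0$ with one prime from each of $X_1,\dots,X_r$.

\begin{lem}\label{grid}
For every $L$ there are a pool $\cQ_0$, disjoint subsets $X_0,\dots,X_r$ of it, and $w\in M$, with $|X_0|$ independent of $L$ and $|X_i|=L+1$ for $i\ge1$, such that for all vertices $x$:
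\begin{enumerate}
\item $\bA(x)\equiv\bA(\emptyset)\bmod 2^{N+\kappa}$;
\item $c_x(\sigma_q)\equiv-2w\bmod2^NM$ for $q\in x\setminus X_0$;
\item for $q\in X_0$, the class of $c_x(\sigma_q)$ modulo $2^NM$ does not depend on $x$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $n_0>r|M/2^NM|$ be divisible by $2^{N+\kappa}D(N+\kappa)!$, and start from a very large pool. By Ramsey's theorem, pass to a large subset on which the coefficient of a square free monomial in $\bA\bmod2^{N+\kappa}$ depends only on its degree. Then (1) holds for all its subsets $x$ of size $n_0$, because the relevant $\binom{n_0}{i}$ vanish modulo $2^{N+\kappa}$.

By Ramsey's theorem again, we may assume that $c_x(\sigma_q)\bmod2^NM$ depends only on the position of $q$ in the ordered set $x$. Some $r$ positions give the same class $-2w$. Let the primes in these positions vary in disjoint intervals of the subset, and fix the others.
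\end{proof}

Choose a base prime $p_i\in X_i$ for $i\geq1$, and let $\cZ$ be the set of the $L^r$ vertices containing no base prime. In a pool containing $\cQ_0$, call a subset $y$ disjoint from $\cQ_0$ \emph{admissible} if $|y|$ is even, if $c_x(F_q)\in2^NM$ for all $q\in y$ and all vertices $x$, and if
\begin{equation}\label{faces}
\bA(x\cup y)\equiv\bA(x),\qquad P_{qj}(x\cup y)\equiv P_{qj}(x)\pmod{2^{N+\kappa}}
\end{equation}
for all vertices $x\notin\cZ$, all $q\in x$ and all $j$. The empty set is admissible.

Fix an admissible $y$ and $z\in\cZ$, with $z\cap X_i=\{z_i\}$. The vertices that use only $p_i$ or $z_i$ from each $X_i$ form a cube $\{0,1\}^r$, where $1$ stands for $z_i$. This is the \emph{lower face} of a cube $\{0,1\}^{r+1}$ whose \emph{upper face} consists of the sets $x\cup y$. Let $x^+=z\cup y$ be the corner $(1,\dots,1)$, and let $\mathbf 1_+$ be its indicator function.

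Let $\Lambda_i$ be the $\Z_2$-span of the characters of $\{0,1\}^i$. It contains every function divisible by $2^i$, and the alternating sum of any of its elements over a $k$-dimensional face is divisible by $2^k$. Functions in $\Lambda$ restrict to $\Lambda_{r+1}$. Put
\[
\cM=M\otimes\Lambda_{r+1}+2^{r-\kappa-2}M\cdot\mathbf 1_+,\qquad(gu)(x)=\chi_x(g)\rho(g)u(x).
\]

\begin{lem}\label{integral}
The cocycle $c_x$ is defined at every corner of the cube, and $\bc=(c_x)_x$ takes values in $\cM$. Moreover $c_{x^+}(\sigma_{z_i})\equiv-2w\bmod 2^{r-\kappa-1}M$.
\end{lem}
\begin{proof}
Modulo $2^{\kappa+1}$, the matrix $\bA$ has degree at most $r$ and equals $\bA(\emptyset)$ at all corners other than $x^+$. Its alternating sum over the cube vanishes, so the same holds at $x^+$.

Call the letters $\sigma_q$ with $q\in y$ new, and the others old. By Lemma \ref{grid} and \eqref{faces}, for an old letter $a$ we have
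\[
\bc(a)\equiv v_a+\Delta_a\mathbf 1_+\pmod{2^NM},
\]
where $v_a$ is a constant in $M$ or the function $-2we_q$. We take $\Delta_{\sigma_q}=0$ if $q\notin x^+$.

On the upper face the matrix $1-(b_{qq'})_{q,q'\in y}$ is invertible over $R\otimes\Lambda_r$. So \eqref{loc} expresses the values at the new letters as $R\otimes\Lambda_r$-linear combinations of those at the old ones. After this substitution, the equations defining $c_x$ have coefficients in $\Lambda_r$ and hold on the upper face. Likewise \eqref{loc} for $q\in z$ holds, with $e_q=1$, on a face of dimension at least $r-1$ through $x^+$.

Taking alternating sums shows that $(\Delta_a)$ satisfies the homogeneous equations at $x^+$ modulo $2^{r-1}$. Thus $\Delta_{\sigma_q}\equiv\sum_jP_{qj}(x^+)\Delta_{g_j}\bmod 2^{r-1}M$ and $\bA(x^+)(\Delta_{g_j})_j\in2^{r-1}(T^2)^s$. It follows that $\Delta_a\in2^{r-\kappa-1}M$ for all old $a$.

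Now let $q\in y$. On the lower face, the old terms inside the bracket of \eqref{loc} add up to $A_qc_x(F_q)\in2^NM$. Passing to the upper face changes their coefficients by elements of $2R\otimes\Lambda_r$. Hence on the upper face $\bc(\sigma_q)\in2M\otimes\Lambda_r+2^{r-\kappa-1}M\mathbf 1_+$, while on the lower face it is zero. So $\bc(a)\in\cM$ for every letter, and \eqref{fox} finishes the proof.
\end{proof}

\paragraph{A reciprocity law.}
For $V^2$-valued functions of the coordinates $2,\dots,r$ put
\[
[f,f']=2^{1-r}\sum_{x\in\{0,1\}^{r-1}}(-1)^{|x|}B(f(x),f'(x)).
\]
Let $\cN=M\otimes\Lambda_{r-1}$, and let $\cD$ consist of the functions supported at $(1,\dots,1)$ with value in $2^{r-\kappa-4}M$. Expanding in characters shows that $[\cN,\cN]\subset\Z_2$ and that $[f,f]$ is even for $f\in\cN$. Also $[\cD,\cN]\subset2^{-r}\Z_2$, and $[\cD,\cD]\subset2\Z_2$ since $r\ge2\kappa+8$.

Let $\Gamma=\{\pm1\}^2$, with generators $\alpha=(-1,1)$ and $\beta=(1,-1)$ and with the character $\eta(\gamma)=\gamma_1\gamma_2$. Put $\xi=\chi_{p_1}\chi_{z_1}$, $\psi=\chi_y$ and $\bar g=(\xi(g),\psi(g))\in\Gamma$. For $u\in\cM$ let $u_{ab}$ be its restriction to the face with first coordinate $a$ and last coordinate $b$, and put
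\[
u_\gamma=\tfrac14\sum_{a,b}\gamma_1^a\gamma_2^b\,u_{ab}=\nu_\gamma+\eta(\gamma)\delta,\qquad \nu_\gamma\in\cN,\ \delta\in\cD .
\]
Then $(gu)_\gamma=g\,u_{\bar g\gamma}$, where on the right $g$ acts as on $u_{00}$. The element $\delta$ is determined modulo $\cN\cap\cD$, so $\lambda_\gamma(u,u')=[\delta,u'_\gamma]$ is well defined modulo $\Z_2$, and
\[
[u_\gamma,u'_{\gamma'}]\equiv\eta(\gamma)\lambda_{\gamma'}(u,u')+\eta(\gamma')\lambda_\gamma(u',u)\pmod{\Z_2}.
\]

Let $\cH$ be the set of triples $(u,\Phi,t)$ with $u\in\cM/2^{r+2}\cM$, with $\Phi_\gamma\in2^{-r}\Z/\Z$, and with $t_{\gamma,\gamma'}\in2^{-r}\Z/4\Z$ for $\gamma\ne\gamma'$, such that
\begin{equation}\label{heis}
\begin{aligned}
t_{\gamma,\gamma'}+t_{\gamma',\gamma}&\equiv[u_\gamma,u_{\gamma'}] &&\pmod 4,\\
t_{\gamma,\gamma'}&\equiv\eta(\gamma)\Phi_{\gamma'}+\eta(\gamma')\big(\lambda_\gamma(u,u)-\Phi_\gamma\big)&&\pmod 1.
\end{aligned}
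\end{equation}
By the preceding congruence, $\cH$ is a finite group under
\[
(u,\Phi,t)(u',\Phi',t')=\big(u+u',\ \Phi_\gamma+\Phi'_\gamma+\lambda_\gamma(u,u'),\ t_{\gamma,\gamma'}+t'_{\gamma,\gamma'}+[u_\gamma,u'_{\gamma'}]\big),
\]
and every pair $(u,\Phi)$ extends to a triple. The group $G$ acts by automorphisms:
\[
g(u,\Phi,t)=\big(gu,\ \eta(\bar g)\eps(g)\Phi_{\bar g\gamma},\ \eps(g)t_{\bar g\gamma,\bar g\gamma'}\big).
\]
For $\tau\in\Gamma$, call a triple \emph{$\tau$-symmetric} if $\Phi_{\tau\gamma}=\eta(\tau)\Phi_\gamma$ and $t_{\tau\gamma,\tau\gamma'}=t_{\gamma,\gamma'}$. Finally put
\[
\varphi(u,\Phi,t)=t_{1,\alpha}+t_{1,\alpha\beta}+t_{\beta,\alpha}+t_{\beta,\alpha\beta}.
\]
This is an integer by \eqref{heis}, and we regard it modulo $2$.

\begin{lem}\label{symm}
(a) Let $\tau\in\{\alpha,\beta\}$, and let $u\in\cM$ satisfy $u_{\tau\gamma}=e\,u_\gamma$ for all $\gamma$, with a fixed sign $e$. Then $u$ extends to a $\tau$-symmetric triple.

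(b) The function $\varphi$ vanishes on $\beta$-symmetric triples, and on $\alpha\beta$-symmetric triples with $u=0$.
\end{lem}
\begin{proof}
(a) Write $\lambda_\gamma=\lambda_\gamma(u,u)$. The hypothesis gives $(1+e)\delta\in\cN$, so $\lambda_{\tau\gamma}=e\lambda_\gamma=-\lambda_\gamma$. Take $\Phi=0$. The conditions \eqref{heis} are then invariant under $\tau$, which permutes freely the unordered pairs not of the form $\{\gamma,\tau\gamma\}$. For the remaining pairs take $t_{\gamma,\tau\gamma}=e[u_\gamma,u_\gamma]/2$. Modulo $1$ this is $e\eta(\gamma)\lambda_\gamma=\eta(\tau\gamma)\lambda_\gamma$, as required.

(b) In the first case $\varphi=2(t_{1,\alpha}+t_{1,\alpha\beta})$, and $t_{1,\alpha}+t_{1,\alpha\beta}\equiv\Phi_\alpha+\Phi_{\alpha\beta}=0\pmod1$. In the second case $t$ is antisymmetric. So $t_{1,\alpha}=-t_{\beta,\alpha\beta}$, and $t_{1,\alpha\beta}$ and $t_{\beta,\alpha}$ are each equal to their own negatives modulo $4$.
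\end{proof}

\begin{lem}\label{lift}
The cocycle $\bc$ lifts to a cocycle $G\to\cH$.
\end{lem}
\begin{proof}
We first lift it on each $G_v$. If $v$ is outside $S$ and belongs to no corner of the cube, everything is unramified, and we may lift the value at Frobenius arbitrarily.

Suppose $v\in S\cup X_0$. All the $\chi_x$ on the cube agree on $G_v$. Split off from $\bc$ the multiple of $\mathbf 1_+$ that has the same alternating sum; the remainder lies in $M\otimes\Lambda_{r+1}$. This writes $\bc_\gamma=\nu_\gamma+\eta(\gamma)\delta$ on $G_v$, where $\nu_\gamma$ and $\delta$ are cocycles with values in $\cN$ and $\cD$ and with classes in $H^1_f$. Their cup products vanish rationally, hence integrally.

Choose cochains $t^0_{\gamma,\gamma'}$ with values in $\Z_2(1)$ and $\Phi_\gamma$ with values in $2^{-r}\Z_2(1)$ whose coboundaries are $-[\nu_\gamma\cup\nu_{\gamma'}]$ and $-[\delta\cup\nu_\gamma]$. We may arrange that $t^0_{\gamma,\gamma'}+t^0_{\gamma',\gamma}=[\nu_\gamma,\nu_{\gamma'}]$. A lift is given by $\Phi$ and
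\[
t_{\gamma,\gamma'}=t^0_{\gamma,\gamma'}+\eta(\gamma)\Phi_{\gamma'}+\eta(\gamma')([\delta,\nu_\gamma]-\Phi_\gamma)+\tfrac12\eta(\gamma\gamma')[\delta,\delta].
\]

Suppose $v=q\in\{p_i,z_i\}$. Let $\mathbf w$ equal $-c_x(\sigma_q)/2$ at the corners containing $q$, and $w$ at the others. By Lemmas \ref{grid} and \ref{integral} and by \eqref{faces}, $\mathbf w\in\cM$. Liftability depends only on the cohomology class, so we may subtract the coboundary of $\mathbf w$. Then $\bc$ vanishes on inertia, and it suffices to lift the $\sigma_q$-invariant element $\bc(F_q)$ to a $\sigma_q$-invariant triple. For $i\ge2$ any lift will do. For $i=1$ use Lemma \ref{symm}(a) with $\tau=\alpha$.

Suppose $v=q\in y$, and write $\sigma=\sigma_q$, $F=F_q$, $u=\bc(\sigma)$, $u'=\bc(F)$. In $\cM/2^{r+2}\cM$ we have
\[
F^3=-1,\qquad u=(1+F+F^2)u',\qquad\sigma u'=-u'.
\]
Twice the exponent of $\cH$ divides $2^{2r+5}$, and hence divides $q-1$. So a lift is a pair of triples $\tilde u,\tilde u'$ over $u,u'$ with $\tilde u\cdot\sigma\tilde u'=\tilde u'\cdot F\tilde u$. Each pairing $(\ ,\ )$ in the group law is $F$-invariant, so
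\[
(u,\sigma u')=-(u',(1+F^{-1}+F^{-2})u')=(u',Fu).
\]
The relation therefore says exactly that
\begin{equation}\label{atq}
\text{the lift of $\bc(F_q)$ is $\beta$-symmetric.}
\end{equation}
This can be arranged by Lemma \ref{symm}(a), since $u'$ is represented by a function supported on the upper face.

We now lift globally, first to $(u,\Phi)$ and then to $(u,\Phi,t)$. Both extensions are central. The first kernel is a permutation module tensored with $\mu_{2^r}$, so its $H^2$ satisfies the Hasse principle and a global $\Phi$ exists.

Locally this $\Phi$ differs from the one chosen above by a cocycle. By Kummer theory that cocycle lifts to a cocycle $\Psi$ with coordinates in $2^{-r}\Z/4\Z$. Adding $\eta(\gamma)\Psi_{\gamma'}-\eta(\gamma')\Psi_\gamma$ to the local $t$ shows that the global $(\bc,\Phi)$ lifts everywhere locally.

The second kernel is a sum of modules induced from twists of $\mu_4$ by characters of order at most $2$. The Cartier dual of such a twist is split by a cyclic extension, so it has no nonzero locally trivial class in $H^1$. By Poitou--Tate duality the Hasse principle holds for $H^2$, and the lift exists.
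\end{proof}

For each $z\in\cZ$ fix a lift in the case $y=\emptyset$, and let $\varphi_z:G\to\Z/2$ be its composition with $\varphi$. These finitely many functions factor through a finite Galois extension $\mathcal K/\Q$.

\begin{lem}\label{recip}
If $y$ is admissible and $\chi_y$ is trivial at all primes ramified in $\mathcal K$, then $\sum_{q\in y}\varphi_z(F_q)=0$ for every $z\in\cZ$.
\end{lem}
\begin{proof}
Take a lift for $y$ and $z$, and let $\varphi':G\to\Z/2$ be its composition with $\varphi$. With $u_\pm=(u_{00}\pm u_{10})/2$, the group law gives
\begin{equation}\label{cob}
\varphi'(gg')-\varphi'(g)-\varphi'(g')=[\bc(g)_+,(g\bc(g'))_-]+\tfrac{1-\xi(g)}2[\bc(g')_+,\bc(g')_-].
\end{equation}
The right side involves only the lower face. So $\theta=\varphi'-\varphi_z$ is a homomorphism $G\to\Z/2$. Hilbert reciprocity, written additively, gives $\sum_v(\theta,\psi)_v=0$.

Suppose $\psi$ is unramified and nontrivial at $v$. Then $v$ lies outside $S$ and the pool, and is unramified in $\mathcal K$. The lift sends inertia at $v$ to triples with $u=0$. By the tame relation, these are symmetric under the image of Frobenius in $\Gamma$, which is $\beta$ or $\alpha\beta$. By Lemma \ref{symm}(b), $\theta$ is unramified at $v$, and the symbol vanishes.

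Only the primes $q\in y$ remain. There $\psi$ is ramified, $\psi(F_q)=1$ and $q\equiv1\pmod4$, so $(\theta,\psi)_q=\theta(F_q)$. Finally $\varphi'(F_q)=0$ by \eqref{atq} and Lemma \ref{symm}(b).
\end{proof}

\begin{lem}\label{indep}
For each $z\in\cZ$ there is a commutator $k_z\in G$, trivial in $\cG_S$, such that $c_x(k_z)=0$ for all vertices $x$, and $\varphi_{z'}(k_z)=1$ if and only if $z'=z$.
\end{lem}
\begin{proof}
Let $c'_x$ be $c_x$ minus the coboundary of $w$. We claim that its values span $M$. If not, $c_x$ equals the coboundary of $w$ in some simple quotient of $M$. If this quotient is trivial, the coboundary is zero. If it is nontrivial, $c_x(g_*)=0$ shows that $\zeta$ fixes the image of $w$, so the coboundary is again zero. This is impossible, since the values of $c_x$ span $M$.

The $c'_x$ are all congruent modulo $2M$. So there are $g,g'\in G$ with $B(c'_x(g),c'_{x'}(g'))$ odd for all vertices $x,x'$. Write $\{\ ,\ \}$ for the group commutator and put
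\[
a=\{\sigma_{z_1},g\},\qquad b=\{\sigma_{z_2},\{\sigma_{z_3},\dots\{\sigma_{z_r},g'\}\dots\}\},\qquad k_z=\{a,b\}.
\]
Both $a$ and $b$ act trivially on every $V\otimes\chi_x$, so $c_x(k_z)=0$. Since $c'_x(\sigma_{z_i})\in2^NM$, we have modulo $2^NM$
\[
c_x(a)\equiv-2e_{z_1}(x)\,c'_x(g),\qquad c_x(b)\equiv(-2)^{r-1}e_{z_2}(x)\cdots e_{z_r}(x)\,c'_x(g').
\]
On the cube of $z'$ the group law gives $\varphi_{z'}(k_z)=[\bc(a)_+,\bc(b)_-]-[\bc(b)_+,\bc(a)_-]$. If $z'\ne z$, one of $\bc(a)$ and $\bc(b)$ is divisible by $2^N$, and the result is $0$. If $z'=z$, it is $\pm B(c'_z(g),c'_{x}(g'))$, where $x$ is $z$ with $z_1$ replaced by $p_1$. This is odd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sel}]
By \eqref{cob} and Lemma \ref{indep}, for each $z\in\cZ$ we can multiply $g_*$ by some of the $k_{z'}$ to get an element $g_z$ with $\varphi_{z'}(g_z)=1$ exactly when $z'=z$. It agrees with $g_*$ in $\cG_S$ and on abelian extensions of $\Q$, and $c_x(g_z)=0$ for all vertices $x$.

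By Chebotarev's theorem choose successively new primes $q_z$ with $F_{q_z}=g_z$ on a large finite Galois extension of $\Q$. We take this extension to contain $\mathcal K$, the field fixed by $\Omega$, and the fields through which the $c_x\bmod2^N$ factor. We also include the square roots of all primes that ramify in $\mathcal K$, lie in $\cQ_0$, or were chosen earlier. After adjusting $F_{q_z}$ by inertia, the $q_z$ together with $\cQ_0$ form a pool.

There are $L^r$ new primes. For a subset $y$ of them, admissibility amounts to the evenness of $|y|$ and the congruences \eqref{faces}. These are $O(L^{r-1})$ polynomial congruences without constant term, whose degrees and moduli are independent of $L$. For $L$ large, Lemma \ref{chev} gives a nonempty admissible $y$. The character $\chi_y$ is trivial at the primes ramified in $\mathcal K$; at $\ell_0$ this holds because $|y|$ is even. If $q_z\in y$, then $\sum_{q\in y}\varphi_z(F_q)=1$, which contradicts Lemma \ref{recip}. Hence $h\le1$.
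\end{proof}

\section{Parity of Selmer ranks}

We show that the parity of $h_n$ changes under twisting in the same way as the root number. The tools come from \cite{Kr,PR,KMR}; see \cite{Mor} for the corresponding problem for abelian varieties.

\begin{lem}\label{parity}
If $E$ is multiplicative at an odd prime $\ell$ and $\chi=\chi_d$ satisfies \eqref{adm}, then
\[
(-1)^{h_n(E_d)-h_n(E)}=\chi(-1)^m\chi(\ell).
\]
\end{lem}
\begin{proof}
For $n=1$ this follows from \eqref{root} and Monsky's theorem \cite{Mon} that $(-1)^{h_1}=w_1$. For $n\ge3$ let
\[
T=(T_2E)^{\otimes n}(1-m),\qquad W=T\otimes\Q_2,\qquad\bar T=T/2T .
\]
The lattice $T$ has a perfect alternating pairing. The space $W$ is the sum of one copy of $V_n(E)$ and of copies of $V_{n'}(E)$ with $n'<n$ odd. Each summand has one-dimensional invariants under the inertia group $I$ at $\ell$, and $\frac12\dim W$ is even. Put $h(\chi)=\dim H^1_f(\Q,W\otimes\chi)$. By induction on $n$ it suffices to prove
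\begin{equation}\label{tensor}
(-1)^{h(\chi)-h(1)}=\chi(\ell)^{\dim W^I}.
\end{equation}
Like $E[2]$, the module $\bar T$ is projective over $\mathbb F_2[\GL_2(\mathbb F_2)]$. As $4\mid\dim\bar T$, every element of $G$ has an even-dimensional fixed space on it.

\emph{Quadratic forms.} If $e_1,e_2$ is a basis of $E[2]$, then $\theta(e_1\otimes y_1+e_2\otimes y_2)=\langle y_1,y_2\rangle$ is a $G$-invariant quadratic form on $\bar T$ whose polar form is the given pairing. The set of $(t,a)\in T\times\Z_2(1)$ with $a\equiv\theta(t)\pmod 2$ is a group under
\[
(t,a)(t',a')=(t+t',a+a'+\langle t,t'\rangle).
\]
It is a central extension of $T$ by $2\Z_2(1)$, and likewise for $T\otimes\chi$. Its quotient by $2^iT\times2^{i+1}\Z_2(1)$, for $i=1,2$, is an extension of $T/2^i$ by $\mu_{2^i}$. The connecting map $Q_i$ from $H^1$ to $H^2$ is a quadratic form whose polar form is, up to sign, the cup product \cite{PR}.

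The local invariants of $Q_i$ on a global class sum to zero. Each $Q_i$ vanishes on the image of $H^1_f(\Q_v,T\otimes\chi)$, because there twice the integral connecting map is a cup product, which vanishes in a torsion free group. The form $Q_2$ vanishes on the image of $H^1(\bar T)$, by the splitting $t\mapsto(2t,4\theta(t))$. The form $Q_1$ does not depend on $\chi$, since $-1$ acts trivially on the first quotient.

\emph{Reduction modulo $2$.} The image $L_v^\chi$ of $H^1_f(\Q_v,T\otimes\chi)$ in $H^1(\Q_v,\bar T)$ is Lagrangian for $Q_1$. The Selmer group $\mathrm{Sel}^\chi\subset H^1(\Q,\bar T)$ defined by these conditions has dimension
\[
h(\chi)+\dim\Sha[2]+\dim\bar T^G,
\]
where $\Sha$ is the quotient of $H^1_f(\Q,W/T\otimes\chi)$ by its divisible part. Flach's pairing on $\Sha$ is perfect and skew-symmetric \cite{Fl}.

Let $x\in\mathrm{Sel}^\chi$. As $\bar T$ is a summand of a permutation module, $H^2(\Q,\bar T)$ satisfies the Hasse principle, so $x$ lifts to $x'\in H^1(\Q,T/4\otimes\chi)$. Locally $x'=x_v+2y_v$, with $x_v$ coming from $H^1_f$ and $y_v\in H^1(\Q_v,\bar T)$. The pairing of $x$ with itself is
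\[
\sum_v\mathrm{inv}_v(y_v\cup x)=\sum_v\mathrm{inv}_vQ_2(x')=0 .
\]
A finite $2$-group with a perfect skew-symmetric pairing that is alternating on the $2$-torsion is a sum of two isomorphic groups \cite{PS}. So $\dim\Sha[2]$ is even.

Apply Lemma \ref{triple} to $\bigoplus L_v^1$, $\bigoplus L_v^\chi$ and the image of global cohomology, over a sufficiently large finite set of places. The last is Lagrangian by Poitou--Tate duality. We get
\[
h(\chi)-h(1)\equiv\sum_v\dim L_v^1/(L_v^1\cap L_v^\chi)\pmod2 .
\]

\emph{Places other than $\ell$.} At a good prime where $\chi$ ramifies, $L_v^1$ consists of the unramified classes and every nonzero class of $L^\chi_v$ is ramified. The term is then the dimension of the fixed space of Frobenius on $\bar T$, which is even. At $\infty$ the term is zero unless $\chi$ is odd and complex conjugation is trivial on $E[2]$. In that case the two conditions are the reductions of the two eigenlattices, and the term is $2^{n-1}$. All other terms away from $\ell$ vanish.

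\emph{The place $\ell$.} We may assume $\chi(\ell)=-1$. Let $F$ be a Frobenius element, and let $A^+$, $A^-$, $A'$ be the kernels of $F-1$, $F+1$, $F^2-1$ on $(W/T)^I$. By \eqref{acyclic}, the Kummer maps identify $L^1_\ell$ with $A^+/2$ and $L_\ell^\chi$ with $A^-/2$.

If halves $b,b'$ of $a\in A^+$ and $a'\in A^-$ give the same Kummer cocycle, then $b-b'\in A'$ and $a=(1+F)(b-b')$. Conversely, every $a\in(1+F)A'$ arises in this way. So the index of $L_\ell^1\cap L_\ell^\chi$ in $L_\ell^1$ is $|A^+||A^-|/|A'|$. The divisible part of $(W/T)^I$ contributes $1$ to this ratio. If $\Phi$ is the finite quotient by the divisible part, the index is therefore
\[
|\Phi^F|\,|\Phi^{-F}|\,/\,|\Phi^{F^2}|.
\]

For $y\in W$ with image in $(W/T)^I$, the map
\[
g\mapsto\tfrac12\big(\langle y,gy\rangle+\theta(gy-y)\big)
\]
is an element of $\mathrm{Hom}(I,\Q_2/\Z_2(1))=\Q_2/\Z_2$. This defines a quadratic form on $\Phi$, invariant under $F$ and $-1$. Its polar form $g\mapsto\langle y',gy-y\rangle$ is perfect because $T$ is self-dual.

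Apply Lemma \ref{triple} in $\Phi\oplus\Phi$, with the difference of the two forms, to the graphs of $1,F,F^2$ and to those of $1,F,-F$. Modulo squares we find $|\Phi^{F^2}|\equiv|\Phi|$ and $|\Phi^F||\Phi^{-F}|\equiv|\Phi||\Phi[2]|$. The term at $\ell$ thus has the parity of $\dim\Phi[2]=\dim\bar T^I-\dim W^I$. As $I$ acts on $\bar T$ through a cyclic group, $\dim\bar T^I$ is even, and \eqref{tensor} follows.
\end{proof}

\section{Central values of complex $L$-functions}

In this section we prove Theorem \ref{conv}, and then Theorem \ref{main}. Let $K=\Q(\sqrt D)$, in which $2=\fp\bar\fp$, and let $\Pi$ be the base change of $\pi$ to $K$. It is cuspidal and conjugate symplectic, with root number $+1$. We assume that $L(\Pi,\frac12)=0$ and will construct a nonzero element of $H^1_f(K,V)$.

Fix an isomorphism $\mathbb C\cong\overline\Q_2$. Let $u$ be the unit root of $E$ at $2$, with $u=-1$ in the multiplicative case, and let $\alpha$ be the unramified character sending geometric Frobenius to $u$. The constituents of $V|_{G_2}$ are $\alpha^{2i-1}\eps^i$ for $1-m\le i\le m$. Those with $i\ge1$ form a subrepresentation $V^+$.

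Put $g=m+1$ and let $\mathbf G=U(g,g)$ be the quasi-split unitary group for $K/\Q$. Identify $\mathbf G(\Q_2)$ with $\GL_{2g}(\Q_2)$ through $\fp$. A holomorphic form has even \emph{weight} $k$ if its type under $U(g)\times U(g)$ is $\det^{k/2}\boxtimes\det^{-k/2}$. Its infinitesimal character is then $\{\pm\frac{k+1-2i}2:1\le i\le g\}$. All forms have Iwahori level at $2$, and in weight $k$ we put
\[
U=2^{gk/2-g^2}\,[\mathrm{Iw}\ \mathrm{diag}(2\cdot1_g,1_g)\ \mathrm{Iw}].
\]
Each eigenvalue of $U$ is $2^{g(k-g)/2}$ times a product of $g$ of the unitarily normalized Satake parameters at $2$.

We use the following from \cite[Theorems 2.5.1 and 2.5.2, Proposition 8.4.1]{Mok}. Every discrete automorphic representation of a quasi-split unitary group has an Arthur parameter $\boxplus\,\Pi_i\boxtimes[b_i]$. A member of the global packet is discrete automorphic exactly when its character on the component group equals Arthur's sign character. Each local packet contains the $L$-packet of the associated Langlands parameter, compatibly with characters.

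\begin{lem}\label{cap}
There is a cuspidal representation $\Theta$ of $\mathbf G$ with parameter $\Pi\boxplus(1\boxtimes[2])$, non-tempered at every place, that contains a nonzero holomorphic form $f$ of weight $2m$ with $Uf=u^{m^2}f$.
\end{lem}
\begin{proof}
For each $v$ choose $\sigma_v$ in the tempered packet of $\Pi_v$ on $U(m,m)$, with $\sigma_\infty$ the holomorphic discrete series of weight $2m$. Let $\Theta_v$ be the Langlands quotient of $\Ind(|\cdot|_K^{1/2}\otimes\sigma_v)$. Modulo the center, the global component group is generated by $-1$ on the summand $1\boxtimes[2]$. This element lies in the identity component of the centralizer of each local Langlands parameter. Arthur's character takes on it the value $\epsilon(\Pi,\frac12)=1$. So $\Theta=\otimes\Theta_v$ is discrete automorphic.

Suppose $\Theta$ is not cuspidal. As $\Pi$ occurs only once in its parameter, $\Theta$ is a residue at $s=\frac12$ of Eisenstein series induced from $|\cdot|_K^s\otimes\sigma'$, with $\sigma'$ cuspidal on $U(m,m)$ of parameter $\Pi$. For a large finite set $\Sigma$ of places, the intertwining operator is the product of
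\[
\frac{L^\Sigma(\Pi,s)\,\zeta^\Sigma(2s)}{L^\Sigma(\Pi,s+1)\,\zeta^\Sigma(2s+1)}
\]
with local operators at $\Sigma$. These converge at $s=\frac12$ since $\sigma'$ is tempered. The zero of $L(\Pi,s)$ cancels the pole of $\zeta(2s)$, so there is no residue. Hence $\Theta$ is cuspidal.

The holomorphic section of weight $2m$ used to form Klingen Eisenstein series lies in $\Ind(|\cdot|_K^{s}\otimes\sigma_\infty)$ with $s=m-\frac{2g-1}2=-\frac12$. It generates an irreducible module, because the scalar generalized Verma modules of weight greater than $g-1$ are irreducible. This submodule is the Langlands submodule $\Theta_\infty$.

Finally $\Theta_2=\pi_2\times1_{\GL(2)}$. Its Jacquet module contains an exponent whose first $g$ entries are $(u/\sqrt2)^j$ for $j=2m-1,\dots,3,1$, from $\pi_2$, and $\sqrt2$, from the trivial representation. Since $g(2m-g)=m^2-1$, the corresponding eigenvalue of $U$ is $u^{m^2}$.
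\end{proof}

Fix a sufficiently small neat level away from $2$ for $f$. Let $\mathbb T$ be the ring generated by $U$ and by all double cosets of this level away from $2$; it is countable but not commutative. Let $S_k$ be the space of cusp forms of weight $k$, and let $S_k^{\rm ord}$ be the part on which the eigenvalues of $U$ are $2$-adic units.

\begin{lem}\label{family}
For a sequence of weights $k\to\infty$ there are simple constituents $Y_k$ of $S_k^{\rm ord}$, of constant dimension and with Hecke eigenvalues in a fixed finite extension of $\Q_2$, whose characters converge $2$-adically to the character of a semisimple $\mathbb T$-module containing the simple module generated by $f$.
\end{lem}
\begin{proof}
For $k\ge2g$, the space $S_k$ embeds in the middle Betti cohomology with coefficients in an algebraic representation defined over $\Q_2$, and $U$ is the optimally normalized integral operator. Modulo $2$, the normalized action of $\mathrm{diag}(2\cdot1_g,1_g)$ on the coefficients is the projection onto a line. By Hida's standard argument, the dimension of the ordinary part is at most the middle Betti number with coefficients in $\mathbb F_2$. Thus $\dim S_k^{\rm ord}$ is bounded, and the Hecke eigenvalues on it are integers in a fixed finite extension of $\Q_2$.

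Consider the Fourier coefficients $a(\mathsf h,x)$ of a form of weight $k$. Here $\mathsf h$ is a Hermitian matrix, and $x\in\mathbf G(\mathbb A_f)$ has component $\mathrm{diag}(x_1,x_2)$ at $2$. Normalize them by the factor $|\det x_1/\det x_2|_2^{-k/2}$. The normalized coefficients determine the form, and are $2$-adically bounded by the $q$-expansion principle. The ring $\mathbb T$ acts on them by integral formulas that do not involve $k$.

There is a form $A$ of positive weight whose normalized expansion is congruent to $1$ modulo $2$ for all $x$. A lift of a power of the Hasse invariant will do. So will a power of the theta series of $E_8\otimes\mathcal O_K$, since nonzero vectors come in pairs $\pm X$. The cusp forms $fA^{2^i}$ converge to $f$, and we let $k$ run through their weights.

After passing to a subsequence, the characters of all constituents of $S_k^{\rm ord}$ converge. The limits are pseudocharacters, and hence characters of semisimple modules \cite{Ta}. Suppose that none contains the module generated by $f$. Choose $t\in\mathbb T\otimes\overline\Q_2$ that kills all the limits and has $tf=f$.

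Let $P_k$ be the characteristic polynomial of $t$ on $S_k^{\rm ord}$, so that $P_k(1)\to1$. Let $P'_k$ be that of $U$ on the non-ordinary part, so that $P'_k$ is integral and $P'_k(u^{m^2})$ is a unit. The operators $P_k(t)P'_k(U)$ are uniformly bounded and kill $S_k$. Applying them to $f-fA^{2^i}$ gives $P_k(1)P'_k(u^{m^2})f\to0$, which is absurd.
\end{proof}

Let $\pi_k$ be a cuspidal representation giving rise to $Y_k$, with parameter $\boxplus\,\Pi_i\boxtimes[b_i]$. Each $\Pi_i$ is conjugate self-dual and regular algebraic up to twist. It is therefore tempered and has a Galois representation satisfying local-global compatibility at all finite places; see \cite{Ca} and the references there. We obtain a semisimple representation
\[
\rho_k=\bigoplus_ir_i\otimes(1\oplus\eps\oplus\dots\oplus\eps^{b_i-1})
\]
of $G_K$, normalized to correspond to the parameter twisted by $|\cdot|^{1/2}$. It satisfies $\rho_k^c\cong\rho_k^\vee(1)$. At $\fp$ it is semistable with Hodge--Tate weights $-\frac12\pm\frac{k+1-2i}2$, where $\eps$ has weight $-1$.

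The $\rho_k$ are unramified outside a fixed finite set, and are defined over a fixed finite extension $\mathcal E/\Q_2$ with integers $\mathcal O$. By Hermite's theorem, such representations with values in $\GL_{2g}(\mathcal O)$ factor through a fixed topologically finitely generated group, and so form a compact set. We pass freely to subsequences. Every limit of the $\rho_k$ has semisimplification $V\oplus1\oplus\eps$.

\begin{lem}\label{ordinary}
Any limit of the $\rho_k$ has, at each of $\fp$ and $\bar\fp$, a locally stable subspace whose constituents are those of $V^+\oplus1$. For large $k$ all $b_i$ equal $1$. No sequence of one-dimensional constituents of the $\rho_k$ converges to $1$.
\end{lem}
\begin{proof}
The eigenvalue of $U$ on $Y_k$ is a unit, so at $\fp$ the Newton and Hodge polygons meet at the vertex $g$. Hence $\rho_k$ has a $G_\fp$-stable subspace $\cF_k$ of dimension $g$ with negative Hodge--Tate weights. Its determinant is $\eps^{g(k+1-g)/2}$ times the unramified character given by that eigenvalue. A limit $\cF$ of these subspaces has determinant $\alpha^{m^2}\eps^{m(m+1)/2}=\det V^+$.

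The $2g$ characters $\alpha^{2i-1}\eps^i$, $1$, $\eps$ are distinct. In the case of good reduction, $\alpha$ has infinite order, and the exponent $m^2$ forces the constituents of $\cF$ that come from $V$ to be those of $V^+$. In the multiplicative case $V|_{G_\fp}$ is uniserial. The subspace that $\cF$ induces on it has dimension $m-1$, $m$ or $m+1$, and the parity of the exponent of $\alpha$ forces $m$. In both cases the exponent of $\eps$ shows that the remaining constituent is $1$. At $\bar\fp$ use the conjugate of $(\rho_k/\cF_k)^\vee(1)$, which also has negative Hodge--Tate weights.

Suppose characters $\theta_k\subset\rho_k$ converge to $1$. For large $k$ they occur in these subspaces at both $\fp$ and $\bar\fp$. The motivic weight of $\theta_k$ is the sum of its two Hodge--Tate weights, so it is at most $-2$.

If some $b_i\ge2$ for infinitely many $k$, the shape of the limit forces $b_i=2$ and $r_i\to1$. But then $r_i$ has motivic weight $0$, a contradiction. So all $b_i$ equal $1$, and $\rho_k$ is pure of weight $-1$. This rules out the $\theta_k$.
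\end{proof}

\begin{lem}\label{mono}
A limit $\rho_\infty$ of the $\rho_k$ is not pure at any finite place $v\nmid2$ of $K$.
\end{lem}
\begin{proof}
Let $v$ lie over $q$. By Lemma \ref{ordinary}, $\pi_{k,q}$ is tempered, and it has bounded level. We may therefore assume that it is a summand of $\Ind(\delta\otimes\nu_k)$, with $\delta$ a fixed discrete series of a Levi subgroup and $\nu_k$ unramified.

Up to fixed factors, the coordinates of $\nu_k$ are eigenvalues of a Frobenius element on $\rho_k$. So we may assume that $\nu_k$ converges $2$-adically to an unramified character $\nu$. The character of the induced representation is a regular function of $\nu$. By Lemma \ref{family}, $\Theta_q$ is thus a subquotient of $\Ind(\delta\otimes\nu)$. Since $\Theta_q$ is not tempered, $\nu$ is not unitary.

Let $\mathcal W$ be the Weil--Deligne representation over $K_v$ attached to $\delta\otimes\nu$, twisted by $|\cdot|^{1/2}$. It is not pure of weight $-1$. It has the same Frobenius eigenvalues as $\rho_\infty$, and its monodromy operator has the same Jordan type as that of every $\rho_k$. So each power of its monodromy has rank at least as large as for $\rho_\infty$. For a pure representation these ranks are the largest that the Frobenius weights allow, and attaining them forces purity. Hence $\rho_\infty$ is not pure.
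\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
We use Ribet's lattice argument. Choose $t\in\mathcal E[G_K]$ acting on $V\oplus1\oplus\eps$ as the projection onto $1$. For large $k$, $\rho_k(t)$ has a simple eigenvalue close to $1$. Let $v_k$ be an eigenvector for it and put $T_k=\mathcal O[G_K]v_k$.

In suitable bases the pairs $(T_k,v_k)$ converge to a pair $(T_\infty,v_\infty)$. Here $tv_\infty=v_\infty$, and $v_\infty$ generates $T_\infty$ by Nakayama's lemma. So $X=T_\infty\otimes\mathcal E$ has the trivial representation as its unique irreducible quotient. As the $\rho_k$ are semisimple, $X$ is a direct summand of a limit $\rho_\infty$. By Lemma \ref{ordinary}, $\dim X>1$. Hence $X$ has a quotient $X'$ that is a non-split extension of $1$ by $\eps$ or by $V\otimes\mathcal E$.

Suppose $X'$ is an extension by $\eps$, and view its class in $K^\times\otimes\mathcal E$ by Kummer theory. The stable subspaces of Lemma \ref{ordinary} split it at $\fp$ and $\bar\fp$. If it had nonzero valuation at some $v\nmid2$, then $X'$ would be pure of weight $-1$ at $v$. So would $\rho_\infty$, which has a filtration with graded pieces $V\otimes\mathcal E$ and $X'$. This contradicts Lemma \ref{mono}. The class therefore lies in $\mathcal O_K^\times\otimes\mathcal E=0$, which is impossible.

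So $X'$ gives a nonzero class in $H^1(K,V)\otimes\mathcal E$. By Lemma \ref{ordinary}, at $\fp$ and $\bar\fp$ it comes from $H^1(V^+)$. It is de Rham there because $V^+$ has negative Hodge--Tate weights, and $H^1_g(V)=H^1_f(V)$ because $D_{\rm cris}(V)^{\varphi=1}=0$. By \eqref{acyclic} there is no condition at the other places. Thus $h_n(E)+h_n(E_D)=\dim H^1_f(K,V)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The conditions on $j(E)$ imply that some quadratic twist of $E$ satisfies $(*)$, so we may assume $(*)$. Let $S$ be a finite set of primes containing $2$ and the bad primes. Consider the $\chi_d$ that are trivial at $S\setminus\{\ell\}$ and unramified at $\ell$.

For each sign of $d$, Lemma \ref{parity} gives a value of $\chi_d(\ell)$ for which $h_n(E_d)$ is even. Apply Theorem \ref{sel} to one such twist, with the set $S\cup\{\infty\}$. We obtain infinitely many $d_+>0$ and $d_-<0$ of this kind with $h_n(E_{d_\pm})$ even and at most $1$, hence zero.

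By \eqref{root} and Lemma \ref{parity}, $w_n(E_{d_+})=w_n(E_{d_-})$. The prime $2$ splits in $\Q(\sqrt{d_+d_-})$. Theorem \ref{conv}, applied to $E_{d_+}$, now gives $L(\Sym^nE_{d_\pm},m)\ne0$.

In particular $w_n(E_{d_+})=+1$. If $w_n(E)=+1$, then \eqref{root} gives $\chi_{d_+}(\ell)=1$, so $d_+$ is a square at every prime of $S$.
\end{proof}

\section{Symmetric power $p$-adic $L$-functions}

Let $p$ be an odd prime of good ordinary reduction for $E$, with unit root $u_p$. By \cite[Theorem B]{DJR} and \cite[Theorem A]{BDW}, there is a bounded measure on $\Z_p^\times$ with the following properties. For $\chi$ wild at $p$ of conductor $p^a>1$, its value is
\begin{equation}\label{interp}
L_p(\Sym^nE,\chi)=C_{E,p}\,c(\chi)\,u_p^{-m^2a}\,L(\Sym^nE,\chi,m),
\end{equation}
where $C_{E,p}\ne0$, and $c(\chi)\ne0$ depends only on $\chi$ and $n$. Its value at the trivial character is a nonzero multiple of $L(\Sym^nE,m)$; the modified Euler factor is nonzero because $\pi_p$ is tempered. On wild characters the measure is given by a power series with bounded coefficients, evaluated at $\chi(1+p)-1$.

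\begin{proof}[Proof of Corollary \ref{rohr}]
The power series for $E_d$ has nonzero constant term. By the Weierstrass preparation theorem it has finitely many zeros in the open unit disc.
\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
Twisting both curves by a character given by Theorem \ref{main}, we may assume $L(\Sym^nE,m)\ne0$. Let $p$ be an odd prime of good ordinary reduction for both curves; such primes have density one. Let $\mathcal L\ne0$ and $\mathcal L'$ be the two power series.

By \eqref{interp} there is a constant $C'$ such that, with $c_a=C'(u'_p/u_p)^{m^2a}$, the series $\mathcal L-c_a\mathcal L'$ vanishes at all wild characters of conductor $p^a$ once $a$ is large. In particular $C'$ and $\mathcal L'$ are nonzero.

Suppose $\mathcal L$ and $\mathcal L'$ are linearly independent. Their span has a basis of integral series with independent reductions. So the Weierstrass degrees of the nonzero elements of the span are bounded, and hence so are their numbers of zeros. This is a contradiction for large $a$. Thus $\mathcal L$ is a multiple of $\mathcal L'$, the $c_a$ are eventually constant, and $u_p^{m^2}=(u'_p)^{m^2}$.

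By Chebotarev's theorem, $\sigma^{m^2}$ has the same trace on $T_2E$ and $T_2E'$ for every $\sigma\in G$. If $E$ and $E'$ were not isogenous over $\overline\Q$, the theorems of Serre and Faltings would show that the image of $G$ is Zariski dense in the group of pairs in $\GL_2\times\GL_2$ with equal determinants. The trace identity fails on that group. So $\mathrm{Hom}_{\overline\Q}(E,E')\cong\Z$. The group $G$ acts on it by some $\chi_d$, and then $E'$ is isogenous to $E_d$ over $\Q$.
\end{proof}

\begin{remark}
The hypothesis at $2$ is used only in Theorem \ref{conv}, and the prime $\ell$ only to adjust parities. Curves that are potentially supersingular at $2$, or whose $j$-invariant is integral at every odd prime, are not covered. The argument gives no positive proportion of non-vanishing twists. It also leaves open whether the $p$-adic $L$-function of $\Sym^nE$ itself is nonzero when $L(\Sym^nE,m)=0$.
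\end{remark}

\end{document}
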